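\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[centering,heightrounded]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\m{{\mathbf m}}
\def\e{{\mathbf e}}
\def\eps{\varepsilon}
\def\pt{\partial}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\covol}{covol}
\numberwithin{equation}{section}

\begin{document}

\title[Transfer of mass for the logarithmic Schr\"odinger equation]{Complete transfer of mass to infinite frequency for the logarithmic Schr\"odinger equation}
\author{Claude}
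\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$ flow of the logarithmic Schr\"odinger equation on an arbitrary irrational flat torus of dimension at least three. We prove that a generic solution sends all of its mass to infinite frequency. Along a set of times of upper density one, it condenses on a single Fourier mode which escapes to infinity. Along another such set, its Fourier coefficients tend to zero uniformly and its values become Gaussian.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

This paper concerns the large time behavior of the solutions to
\begin{equation}
\label{eq:1.1}
i\pt_t u+\Delta u+g(u)=0,\quad u_{\mid t=0}=\varphi,\qquad g(z)=\lambda z\ln(|z|^2),
\end{equation}
where $\lambda\in\R\setminus\{0\}$ and $x$ belongs to a flat torus $\T=\R^d/\Gamma$, endowed with its probability Haar measure. The frequencies form the lattice $\Lambda=\{k\in\R^d: k\cdot\Gamma\subset 2\pi\Z\}$. The torus is called \emph{irrational} if the quadratic form $|k|^2$ on $\Lambda$ is not a multiple of a rational form. Up to scaling and isometry, this excludes only countably many tori.

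The model \eqref{eq:1.1} is due to Bia{\l}ynicki-Birula and Mycielski \cite{BM}. Its Cauchy theory rests on the inequality of Cazenave and Haraux \cite{CH},
\begin{equation}
\label{eq:1.2}
\bigl|\IM\bigl[(g(z_1)-g(z_2))\overline{(z_1-z_2)}\bigr]\bigr|\le 2|\lambda|\,|z_1-z_2|^2 .
\end{equation}
We start from two facts.
\begin{itemize}
\setlength{\itemsep}{3pt}
\item Carles, Hayashi and Ozawa \cite[Theorems 1.1 and 2.3]{CHO} showed that each $\varphi\in H^1$ generates a unique solution in $C(\R,H^1)$, and that the flow $\Phi_t$ extends to $L^2$, with
\begin{equation}
\label{eq:1.3}
\|\Phi_t\varphi-\Phi_t\psi\|_{L^2}\le e^{2|\lambda t|}\|\varphi-\psi\|_{L^2}.
\end{equation}
Their proof is written for $\Gamma=\Z^d$ and does not use the shape of the lattice. They also obtained $\|\Phi_t\varphi\|_{H^s}\lesssim e^{2|\lambda t|}\|\varphi\|_{H^s}$ for $0<s<1$.
\item The mass $\|u\|_{L^2}^2$ is conserved, and $\Phi_t(z\varphi)=ze^{i\lambda t\ln|z|^2}\Phi_t\varphi$ for $z\neq0$. For $\varphi\in H^1$, the energy $\|\nabla u\|_{L^2}^2-\lambda\int|u|^2\ln(|u|^2)$ yields $\|\Phi_t\varphi\|_{H^1}\lesssim\|\varphi\|_{H^1}$ uniformly in time. Hence every finite energy orbit is relatively compact in $L^2$.
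\end{itemize}
The results on the dynamics of \eqref{eq:1.1} that we know of, such as \cite{Caz,CG} on $\R^d$, use the energy. The construction of \cite{CHO} therefore raises two questions:
\begin{itemize}
\setlength{\itemsep}{3pt}
\item Do $L^2$ solutions also remain in a compact set, or can their mass escape to infinite frequency?
\item Does any of the stability provided by the energy survive in $L^2$?
\end{itemize}

The first question is a strong form of the forward cascade problem for Schr\"odinger equations on compact domains; see \cite{Bo}. For power nonlinearities, transfers to high frequencies over finite time intervals were constructed in \cite{Ku,CKSTT,CF,GK}, and on irrational tori in \cite{GiG}. Orbits with unbounded Sobolev norms were found for modified equations in \cite{Ha}, on $\R\times\T^d$ in \cite{HPTV}, and for generic data of the Szeg\H o equation in \cite{GG}; see also the recent preprint \cite{Chen} on the cubic equation. These unbounded orbits concern norms above the conserved ones, whose growth only requires a vanishing fraction of the mass to reach high frequencies.

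Our main result says that for \eqref{eq:1.1} the whole mass escapes, and that this is the generic behavior. Recall that a measurable set $\mathcal A\subset\R_+$ has upper density one if $\limsup_{T\to\infty}|\mathcal A\cap[0,T]|/T=1$.

\begin{theorem}
\label{thm:1.1}
Let $\T$ be an irrational torus of dimension $d\ge3$, and let $\lambda\ne0$. For every $\varphi$ in a dense $G_\delta$ subset of $L^2(\T)$, there are sets $\mathcal C,\mathcal E\subset\R_+$ of upper density one such that $u(t)=\Phi_t\varphi$ has the following properties.
\begin{enumerate}
\item[(i)] \emph{Condensation.} There are $k(t)\in\Lambda$ and $c(t)\in\C$ such that
\[
\|u(t)-c(t)e^{ik(t)\cdot x}\|_{L^2}\to0\quad\text{and}\quad|k(t)|\to\infty\qquad\text{as }t\to\infty,\ t\in\mathcal C.
\]
\item[(ii)] \emph{Spreading.} As $t\to\infty$ with $t\in\mathcal E$, we have $\sup_{k\in\Lambda}|\hat u(t,k)|\to0$, and the law of the random variable $x\mapsto u(t,x)$ converges to the circular complex Gaussian law of variance $\|\varphi\|_{L^2}^2$.
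\end{enumerate}
In particular, $u(t)\rightharpoonup0$ weakly in $L^2$ as $t\to\infty$ in $\mathcal C\cup\mathcal E$.
\end{theorem}

The answer to the second question is negative, even for $\lambda<0$, when the constants minimize the energy at fixed mass.

\begin{corollary}
\label{cor:1.2}
Under the same assumptions, let $\mathbb S$ be the unit sphere of $L^2(\T)$.
\begin{enumerate}
\item[(a)] No nonempty compact invariant subset of $L^2\setminus\{0\}$ is Lyapunov stable. In particular, every nonzero standing wave is orbitally unstable in $L^2$.
\item[(b)] For all $\varphi,\psi\in\mathbb S$ and $\eps>0$, there are $\varphi',\psi'\in\mathbb S$, within $\eps$ of $\varphi,\psi$ respectively, and $t,t'>0$ such that $\|\Phi_t\varphi'-\Phi_{-t'}\psi'\|_{L^2}<\eps$. Hence every uniformly continuous conserved quantity on $\mathbb S$ is constant.
\item[(c)] The ratio $\|\Phi_t\varphi\|_{H^s}/\|\varphi\|_{H^s}$, which is bounded uniformly in $(t,\varphi)$ for $s=0$ and $s=1$, is unbounded for $0<s<1/2$.
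\end{enumerate}
\end{corollary}

The proof has three ingredients.
\\[2pt]
\noindent\emph{1.\,A small mass can move a large one.}
Given a large integer $p$, we add to $\varphi$ high frequency plane waves of total mass $O(1/p)$. Their frequencies are tuned to the following resonance: $p$ units of mass from the original solution and one unit from a \emph{pump} give $p-1$ units in a \emph{receiver} and one unit in each mode of a \emph{pair}. The logarithm allows such interactions at every order. The resulting system is derived by multiphase geometric optics, as in \cite{CDS}.
\\[2pt]
\noindent\emph{2.\,The transfer takes place whatever the original solution does.}
Each pair solves a Zakharov--Shabat system whose spectral parameter is its detuning from resonance. If the detunings fill an interval, a trace formula forces the pairs to grow as long as some of the original mass remains. The interval must be bounded below before the energy is known, and this is where we use the specific form of $g$. We use many weak pumps to avoid the saturation caused by the interaction between pairs, which is familiar in the theory of spin waves \cite{ZLS}.
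\\[2pt]
\noindent\emph{3.\,Irrationality provides the detunings.}
This follows from the theorem of Eskin, Margulis and Mozes \cite{EMM}. We then pass from finite to infinite time by Baire's theorem, as in \cite{Ha,GG}.
\\[2pt]
\indent
Section~\ref{sec:2} introduces the resonant system, and Section~\ref{sec:3} proves that it transfers the mass. The frequencies are chosen in Section~\ref{sec:4}. In Section~\ref{sec:5} we return to \eqref{eq:1.1} and prove the results stated above. The trace formula is proved in Appendix~\ref{sec:A}.

\subsection*{Notation}
The Wirtinger derivatives on $\C$ are $\pt$ and $\bar\pt$. We denote by $G$ a circular complex Gaussian variable of variance one. All the angles $\theta_\nu$ below are uniform on $\R/2\pi\Z$, independent of each other and of $G$. The symbol $\E$ is the average over $G$ and the angles, at fixed $x$, and $\langle\cdot\rangle=\int_\T\E(\cdot)\,dx$.

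The Fourier transform in time is $\tilde f(\omega)=\int e^{i\omega t}f(t)\,dt$, and the \emph{spectrum} of $f$ is the support of $\tilde f$. Thus free Schr\"odinger waves have their spectrum in $[0,\infty)$. We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may always depend on $\lambda$ and $\T$.

\section{The resonant system}
\label{sec:2}

For $\sigma>0$, set $g_\sigma(z)=\E\,g(z+\sqrt\sigma\,G)$, and define $F_\sigma$ in the same way from $F(z)=\lambda|z|^2(\ln(|z|^2)-1)$, so that $\bar\pt F_\sigma=g_\sigma$. We have
\[
\pt g=\lambda(\ln(|z|^2)+1),\qquad\bar\pt g=\lambda z/\bar z,\qquad\pt\bar\pt g=\lambda/\bar z .
\]
Hence $g_\sigma$ is smooth, $\pt g_\sigma$ is real, and, locally uniformly in $\sigma>0$,
\begin{equation}
\label{eq:2.1}
\frac{|g_\sigma(z)|}{1+|z|}+|\nabla g_\sigma(z)|\lesssim\ln(2+|z|),\qquad|\nabla^mg_\sigma(z)|\lesssim_m1\quad(m\ge2).
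\end{equation}

A \emph{configuration} consists of an integer $p\ge2$, three disjoint finite sets $\mathcal J$ (pairs), $\mathcal P$ (pumps), $\mathcal R$ (receivers), maps $\mathcal J\to\mathcal P\to\mathcal R$, and a label $(\xi_j,\omega_j)\in\Lambda\times\R$ for each $j\in\mathcal J$. When a pair $j$ is given, $l$ denotes its pump; when a pump $l$ is given, $r$ denotes its receiver. We write $j\to l$ and $j\to r$ for these relations. We attach an angle to each element of $\mathcal J\cup\mathcal P\cup\mathcal R$, and set
\[
\theta_j'=\theta_l-(p-1)\theta_r-\theta_j+\xi_j\cdot x .
\]
The unknowns are a function $v(t,x)$ and complex amplitudes $R_r(t)$, $P_l(t)$, $A_j(t)$, $B_j(t)$. They are gathered in the profile
\[
Z=v+\sum_rR_re^{i\theta_r}+\sum_lP_le^{i\theta_l}+\sum_j\bigl(A_je^{i\theta_j}+B_je^{i\theta_j'}\bigr).
\]
With $\beta=1/p$, the resonant system is
\begin{equation}
\label{eq:2.2}
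\begin{gathered}
i\pt_tv+\Delta v+\E\,g_\beta(Z)=0,\\
i\dot R_r+\langle g_\beta(Z)e^{-i\theta_r}\rangle=0,\qquad
i\dot P_l+\langle g_\beta(Z)e^{-i\theta_l}\rangle=0,\\
i\dot A_j+\langle g_\beta(Z)e^{-i\theta_j}\rangle=0,\qquad
i\dot B_j-\omega_jB_j+\langle g_\beta(Z)e^{-i\theta_j'}\rangle=0 .
\end{gathered}
\end{equation}
The replacement of $g$ by $g_\beta$ will be produced in Section~\ref{sec:5} by additional plane waves of total mass $\beta$.

\begin{lemma}
\label{lem:2.1}
For any initial data with $v(0)\in H^1$, the system \eqref{eq:2.2} has a solution with $v\in L^\infty(\R_+,H^1)\cap W^{1,\infty}(\R_+,H^{-1})$ and $C^1$ amplitudes, for which
\begin{equation}
\label{eq:2.3}
\begin{gathered}
|A_j|^2-|B_j|^2,\qquad|P_l|^2+\sum_{j\to l}|B_j|^2,\\
|R_r|^2-(p-1)\sum_{j\to r}|B_j|^2,\qquad\|v\|_{L^2}^2+p\sum_j|B_j|^2
\end{gathered}
\end{equation}
are constant, and $\mathcal H(t)\le\mathcal H(0)$, where $\mathcal H=\|\nabla v\|_{L^2}^2+\sum_j\omega_j|B_j|^2-\langle F_\beta(Z)\rangle$.
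\end{lemma}

\begin{proof}
Restrict $v$ to finitely many Fourier modes. We get a Hamiltonian system with Hamiltonian $\mathcal H$. Shifting $\theta_j$, $\theta_l$ or $\theta_r$ does not change $\langle F_\beta(Z)\rangle$ and amounts to rotating some of the amplitudes. This gives the first three conservation laws. The fourth follows from them and from the conservation of $\langle|Z|^2\rangle$. By the Gagliardo--Nirenberg inequality, $|\langle F_\beta(Z)\rangle|\lesssim1+\|v\|_{H^1}$, so $v$ is bounded in $H^1$ and $\pt_tv$ in $H^{-1}$. We remove the truncation by compactness in $C([0,T],H^s)$, $s<1$.
\end{proof}

From now on, a solution of \eqref{eq:2.2} means a solution with these properties. Uniqueness will not be needed.

\section{Transfer of mass in the resonant system}
\label{sec:3}

Given integers $p,n,M,D$, a finite set $\Xi\subset\Lambda$ and a compact interval $J$, consider the following configuration. There are $n$ receivers, and each has $M$ pumps. Each pump has one pair for each label $(\xi,\omega)$, where $\xi\in\Xi$ and $\omega$ runs through $D$ equally spaced points spanning $J^+=J+[-1,1]$. We set $\mu=2/(npM)$ and take the initial data
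\begin{equation}
\label{eq:3.1}
v=\varphi,\quad R_r=\frac1{\sqrt{np}},\quad P_l=\sqrt\mu,\quad A_j=\sqrt{\frac{\mu}{D\,\#\Xi}},\quad B_j=0,
\end{equation}
with $\|\varphi\|_{L^2}=1$. Note that there are $2/(p\mu)$ pumps. Group each pump with its pairs:
\[
X_l=P_le^{i\theta_l}+\sum_{j\to l}\bigl(A_je^{i\theta_j}+B_je^{i\theta_j'}\bigr),\qquad\sigma(t)=\beta+\sum_l\E|X_l|^2 .
\]
By \eqref{eq:2.3}, $\sum_{j\to l}|B_j|^2\le\mu$ and $\sum_j|B_j|^2\le1/p$. Therefore, at all times,
\begin{equation}
\label{eq:3.2}
\begin{gathered}
\|v\|_{L^2}\le1,\qquad\frac1{np}\le|R_r|^2\le\frac2n,\qquad\sum_l|P_l|^2\ge\frac1p,\\
\E|X_l|^2\le3\mu,\qquad\sigma=\frac{6-\|v\|_{L^2}^2}{p}.
\end{gathered}
\end{equation}
Given $x$ and the angles of the receivers, the variables $X_l$ are independent, with $\E X_l=\E X_l^2=0$. Khintchine's inequality gives $\E|X_l|^3\lesssim\mu^{3/2}$, and bounds each moment of $Z-v$ by an absolute constant. Replacing the $X_l$ one at a time by Gaussian variables (Lindeberg's argument), we obtain, for the same conditional average,
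\begin{equation}
\label{eq:3.3}
\Bigl|\E f\Bigl(\sum_lX_l\Bigr)-\E f\bigl(\sqrt{\sigma-\beta}\,G\bigr)\Bigr|\lesssim\sqrt\mu\,\|\nabla^3f\|_{L^\infty}.
\end{equation}

The aim of this section is the following statement.

\begin{proposition}
\label{prop:3.1}
For each $p\ge2$ there is $n_0(p)$ with the following property. Let $n=1$ or $n\ge n_0(p)$, and let $\eta\in(0,1)$ and $K\ge1$. There exist $\Xi,J,M,D$ and $T\ge K$ such that, whenever $\|\varphi\|_{L^2}=1$ and $\|\varphi\|_{H^1}\le K$, any solution of \eqref{eq:2.2} with data \eqref{eq:3.1} satisfies
\[
\frac1T\int_0^T\|v(t)\|_{L^2}^2\,dt\le\eta .
\]
\end{proposition}

We need two lemmas. The first one shows that the coefficient of the resonance has a sign.

\begin{lemma}
\label{lem:3.2}
Let $n=1$ or $n\ge n_0(p)$, where $n_0(p)$ is large enough. If $\frac1{np}\le|R_r|^2\le\frac2n$ for all $r$ and $\frac5p\le\sigma\le\frac6p$, then for $z\neq0$,
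\[
\E\Bigl[\pt\bar\pt g_\sigma\Bigl(z+\sum_{r'}R_{r'}e^{i\theta_{r'}}\Bigr)e^{i(p-1)\theta_r}\Bigr]
=\lambda\,(-\bar R_r)^{p-1}\,\bar z^{-p}\,\Pi_r(|z|),
\]
where $\Pi_r$ is real and $\Pi_r(s)\sim\min(s,1)^{2p}$, with constants depending only on $p$.
\end{lemma}

\begin{proof}
Let $w=\sum R_{r'}e^{i\theta_{r'}}+\sqrt\sigma\,G$. The left-hand side is $\lambda\,\E[e^{i(p-1)\theta_r}/(\bar z+\bar w)]$. Rotate $G$ and all the angles by the same amount $\theta$, and average in $\theta$. Since
\[
\frac1{2\pi}\int_0^{2\pi}\frac{e^{i(p-1)\theta}}{\bar z+e^{-i\theta}\bar w}\,d\theta=(-\bar w)^{p-1}\bar z^{-p}\,\mathbf 1_{|w|<|z|},
\]
the formula holds with
\[
\Pi_r(s)=\int_{|w|<s}\bar w^{p-1}f(w)\,dw,\qquad
f(w)=\frac{\rho^{1-p}}{2\pi}\int_0^{2\pi}\phi(w-\rho e^{i\theta})e^{i(p-1)\theta}\,d\theta .
\]
Here $\rho=|R_r|$, and $\phi$ is the density of $\sum_{r'\ne r}R_{r'}e^{i\theta_{r'}}+\sqrt\sigma\,G$. As $\phi$ is radial, $f$ is $w^{p-1}$ times a smooth real radial function.

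If $n=1$, then $\phi$ is Gaussian and
\[
\Pi_r(s)=\frac{2}{\sigma\rho^{p-1}}\int_0^sy^pe^{-(y^2+\rho^2)/\sigma}I_{p-1}(2\rho y/\sigma)\,dy .
\]
The modified Bessel function $I_{p-1}$ is positive on $(0,\infty)$ and vanishes exactly to order $p-1$ at zero, which gives the claim.

Now consider any sequence of admissible parameters with $n\to\infty$. By the central limit theorem, the uniform moment bounds and the smoothing by $\sqrt\sigma\,G$, a subsequence of the densities $\phi$ converges in the Schwartz space to a Gaussian density $\phi_\infty$, of variance $\sigma_\infty>0$. Since $\rho\to0$, Taylor's formula gives
\[
f\to\frac{(-\bar\pt)^{p-1}\phi_\infty}{(p-1)!}=\frac{w^{p-1}\phi_\infty}{(p-1)!\,\sigma_\infty^{p-1}}
\]
in the Schwartz space. All these functions vanish to order $p-1$ at the origin, so $f/w^{p-1}$ converges uniformly. Hence $\Pi_r(s)/\min(s,1)^{2p}$ converges uniformly to a function which is bounded above and below by positive constants. The claim follows for large $n$.
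\end{proof}

The second lemma is a localized form of the trace formula for the Zakharov--Shabat system. Trace formulas of this type are classical; see \cite{DK}, and \cite{Ki} for a version which is local in the spectral parameter. We give a proof in Appendix~\ref{sec:A}.

\begin{lemma}
\label{lem:3.3}
Let $q$ be continuous on $[0,T]$ and zero elsewhere, with $|q|\le\eps\le1$. Let $(a,b)(t,\omega)$ solve
\begin{equation}
\label{eq:3.4}
\dot a=-i\bar q\,b,\qquad\dot b=-i\omega b+iq\,a,\qquad(a,b)_{\mid t=0}=(1,0).
\end{equation}
For every compact interval $J$ with $|J|\ge1$,
\[
\int_{J^+}\ln(|a(T,\omega)|^2)\,d\omega\ge\frac14\int_J|\tilde q(\omega)|^2\,d\omega-C|J|\,T\eps^{5/2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:3.1}]
We take $J=[-(p+1)W,W']$ with $W,W'\ge1$, and choose the parameters in the order $W$, $(\Xi,W')$, $M$, $T$, $D$. The solution depends on all of them, but each estimate below is uniform in the parameters which have not yet been chosen. Constants may depend on $p,n,\eta,K$. We assume that $T\ge4/\eta$ and that the conclusion fails, so that
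\begin{equation}
\label{eq:3.5}
\int_1^{T-1}\|v(t)\|_{L^2}^2\,dt\ge\frac{\eta T}2 .
\end{equation}

\smallskip
\noindent\emph{Step 1. A priori bounds.}
Since $\sum_j\omega_j|B_j|^2\ge-2W$, the energy inequality gives $\|v\|_{H^1}^2\lesssim W$. By \eqref{eq:2.1} and the Gagliardo--Nirenberg inequality, for every $\eps>0$,
\begin{equation}
\label{eq:3.6}
\|(i\pt_t+\Delta)v(t)\|_{L^2}\lesssim_\eps W^\eps .
\end{equation}
We use the Strichartz estimate of Bourgain and Demeter \cite{BD}, which holds on every flat torus: if $f$ has frequencies of size at most $Q\ge1$, then
\[
\|e^{it\Delta}f\|_{L^{2+4/d}([0,1]\times\T)}\lesssim_\eps Q^\eps\|f\|_{L^2}.
\]
We apply it, through Duhamel's formula and \eqref{eq:3.6}, to the frequencies of $v$ below $W^d$. The other frequencies contribute $O(1)$, by the embedding $H^{d/(d+2)}\subset L^{2+4/d}$. Thus $v$ is $O_\eps(W^\eps)$ in $L^{2+4/d}$ on each unit time interval. By \eqref{eq:3.5} and H\"older's inequality, the subset of $[1,T-1]\times\T$ where $|v|^2\ge\eta/4$ has measure $\gtrsim_\eps TW^{-\eps}$. Therefore
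\begin{equation}
\label{eq:3.7}
\int_1^{T-1}\!\!\int_\T\min(|v|,1)^{2p}\,dx\,dt\gtrsim_\eps TW^{-\eps}.
\end{equation}

\smallskip
\noindent\emph{Step 2. The equations of the pairs.}
Set $\alpha(t)=\langle\pt g_\beta(Z)\rangle$, which is real and $O(1)$, and $\vartheta(t)=\int_0^t\alpha$. For a pump $l$ and $\xi\in\Xi$, let
\[
q_{l,\xi}(t)=e^{-2i\vartheta}\bigl\langle\bar\pt g_\beta(Z)\,e^{-i(\theta_l-(p-1)\theta_r+\xi\cdot x)}\bigr\rangle .
\]
Neither $Z-A_je^{i\theta_j}-B_je^{i\theta_j'}$ nor $\theta_j+\theta_j'$ depends on $\theta_j$. Expanding $g_\beta(Z)$ to first order in $(A_j,B_j)$ and averaging in $\theta_j$, we get from \eqref{eq:2.1}
\begin{equation}
\label{eq:3.8}
\begin{aligned}
i\dot A_j+\alpha A_j+e^{2i\vartheta}q_{l,\xi_j}\bar B_j&=O(|A_j|^2+|B_j|^2),\\
i\dot B_j+(\alpha-\omega_j)B_j+e^{2i\vartheta}q_{l,\xi_j}\bar A_j&=O(|A_j|^2+|B_j|^2).
\end{aligned}
\end{equation}
Note that $q_{l,\xi_j}$ does not depend on $\omega_j$.

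Next, expand $\bar\pt g_\beta(Z)$ to first order in $X_l$, and average over the angles of $l$ and of its pairs. For this average, $\E[X_le^{-i\theta_l}]=P_l$ and $\E[\bar X_le^{-i\theta_l}]=0$. Hence
\[
q_{l,\xi}=e^{-2i\vartheta}P_l\bigl\langle\pt\bar\pt g_\beta(Z)\,e^{i(p-1)\theta_r-i\xi\cdot x}\bigr\rangle+O(\mu).
\]
By \eqref{eq:3.3}, this becomes
\begin{equation}
\label{eq:3.9}
q_{l,\xi}(t)=Y_{l,\xi}(t)+O(\mu),\qquad Y_{l,\xi}(t)=\int_\T Y_l(t,x)e^{-i\xi\cdot x}\,dx,
\end{equation}
where
\begin{equation}
\label{eq:3.10}
Y_l=e^{-2i\vartheta}P_l\,\E\Bigl[\pt\bar\pt g_\sigma\Bigl(v+\sum_{r'}R_{r'}e^{i\theta_{r'}}\Bigr)e^{i(p-1)\theta_r}\Bigr].
\end{equation}
By Lemma~\ref{lem:3.2},
\[
Y_l=c_l(t)\,\bar v^{-p}\,\Pi_r(t,|v|),\qquad c_l=\lambda e^{-2i\vartheta}P_l(-\bar R_r)^{p-1}.
\]
We have $|\dot R_r|\lesssim1$. Subtracting $g_\beta(Z-X_l)$ in the equation for $P_l$ gives $|\dot P_l|\lesssim\sqrt\mu$. These bounds, like the bound on $\alpha$, use only the $L^2$ norm of $v$. With \eqref{eq:3.2}, we get
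\begin{equation}
\label{eq:3.11}
|c_l|+|\dot c_l|\lesssim\sqrt\mu,\qquad\sum_l|c_l|^2\gtrsim1,
\end{equation}
uniformly in $W$. We extend $q_{l,\xi}$ and $Y_l$ by zero outside $[0,T]$.

\smallskip
\noindent\emph{Step 3. The spectrum of $Y_l$ meets $J$.}
The $H^1$ bound of Step~1 grows with $W$, so compactness cannot be used to choose the lower end of $J$. Instead we test $Y_l$ against a version of $v^p$ whose spectrum is bounded below.

Let $0\le\chi\le1$ be supported in $[0,T]$ and equal to one on $[1,T-1]$, with $|\chi'|\le2$. Let $h$ be the part of $\chi v$ with spectrum in $[-W,\infty)$. The symbol of $i\pt_t+\Delta$ is $\omega-|k|^2$, so \eqref{eq:3.6} gives
\[
\|h\|_{L^2(\R\times\T)}\le T^{1/2},\qquad\|h-\chi v\|_{L^2(\R\times\T)}\lesssim T^{1/2}W^{-1/2}.
\]
We truncate $h$ at the level $\Theta=W^{1/(2p)}$ by means of an outer function, a standard device in the theory of Hardy spaces (see e.g.\ \cite{Kis}). Let $\psi$ be twice the part of $\ln^+(|h|/\Theta)$ with spectrum in $[0,\infty)$. Then
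\[
\RE\psi=\ln^+(|h|/\Theta)\ge0,\qquad\|\psi\|_{L^2(\R\times\T)}\le2T^{1/2}/\Theta .
\]
For almost every $x$, the function $t\mapsto e^{-\psi(t,x)}$ belongs to the space $H^\infty$ of the lower half-plane. Hence $he^{-\psi}$ has spectrum in $[-W,\infty)$, and it is bounded by $\Theta$.

Extend $c_l$ by constants outside $[0,T]$ and mollify it at scale $1/W$. This gives $c_l^\flat$, with spectrum in $[-W,W]$ and $|c_l^\flat-c_l|\lesssim\sqrt\mu/W$. The test function
\[
\Psi_l=c_l^\flat\,(he^{-\psi})^p
\]
has spectrum in $[-(p+1)W,\infty)$, and $\|\Psi_l\|_{L^2(\R\times\T)}^2\lesssim\mu TW$.

In $Y_l\bar\Psi_l$, replace successively $c_l^\flat$ by $c_l$, then $h$ by $\chi v$, then $e^{-\psi}$ by $1$. Using $\Pi_r\lesssim1$, $|v|^{-p}\Pi_r\lesssim(1+|v|)^{-p}$ and $|1-e^{-p\psi}|\le p|\psi|$, we find on $[0,T]\times\T$
\[
\bigl|Y_l\bar\Psi_l-|c_l|^2\chi^p\,\Pi_r\bigr|\lesssim\mu\bigl(\Theta^pW^{-1}+\Theta^{p-1}|h-\chi v|+|\psi|\bigr).
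\]
The integral of the right-hand side is $O(\mu TW^{-1/(2p)})$. We sum over the $O(1/\mu)$ pumps. By Lemma~\ref{lem:3.2}, \eqref{eq:3.11}, and \eqref{eq:3.7} with $\eps=1/(4p)$,
\[
\sum_l\RE\iint Y_l\bar\Psi_l\,dx\,dt\ge T\bigl(cW^{-1/(4p)}-CW^{-1/(2p)}\bigr).
\]
We fix $W$ so that the right-hand side is positive. From now on constants may depend on $W$. By the Cauchy--Schwarz inequality and Plancherel's theorem, there is $c_0>0$ such that
\[
\sum_l\sum_{\xi\in\Lambda}\int_{-(p+1)W}^\infty|\tilde Y_{l,\xi}(\omega)|^2\,d\omega\ge2c_0T .
\]

Now $v$ is bounded in $H^1$ and $\frac12$-H\"older continuous in $L^2$. The expectation in \eqref{eq:3.10} is a bounded Lipschitz function of $v$, $(R_{r'})$ and $\sigma$. Therefore, for $|s|\le1$,
\[
\|\nabla Y_l\|_{L^2(\R\times\T)}^2\lesssim\mu T,\qquad\|Y_l(\cdot+s)-Y_l\|_{L^2(\R\times\T)}^2\lesssim\mu T|s| .
\]
The region where $|\xi|>W'$ or $\omega>W'$ thus contributes $O(T/W')$ to the preceding sum. We fix $W'$ large and $\Xi=\{\xi\in\Lambda:|\xi|\le W'\}$, and obtain
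\begin{equation}
\label{eq:3.12}
\sum_l\sum_{\xi\in\Xi}\int_J|\tilde Y_{l,\xi}(\omega)|^2\,d\omega\ge c_0T .
\end{equation}

\smallskip
\noindent\emph{Step 4. Conclusion.}
Let $a_{l,\xi}$ be given by \eqref{eq:3.4} with $q=q_{l,\xi}$, which is $O(\sqrt\mu)$. By Lemma~\ref{lem:3.3}, \eqref{eq:3.9} and \eqref{eq:3.12},
\begin{equation}
\label{eq:3.13}
\sum_l\sum_{\xi\in\Xi}\int_{J^+}\ln(|a_{l,\xi}(T,\omega)|^2)\,d\omega\ge\Bigl(\frac{c_0}8-C\mu^{1/4}\Bigr)T\ge\frac{c_0T}{16},
\end{equation}
once $M$ is fixed large enough. We then fix $T\ge\max(K,4/\eta)$ such that $c_0T/16>3nM\,\#\Xi\,|J^+|$.

Finally let $D\to\infty$, so that $A_j(0)\to0$. By \eqref{eq:3.8} and Gronwall's lemma, $|A_j|+|B_j|\lesssim_TA_j(0)$ on $[0,T]$. Hence $(e^{i\vartheta}\bar A_j,e^{-i\vartheta}B_j)/A_j(0)$ solves \eqref{eq:3.4}, with $q=q_{l,\xi_j}$ and $\omega=\omega_j$, up to an error $O_T(A_j(0))$. It follows that
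\[
|A_j(T)|/A_j(0)=|a_{l,\xi_j}(T,\omega_j)|+o(1),
\]
uniformly in $j$. Moreover $|a_{l,\xi}|+|\pt_\omega a_{l,\xi}|\lesssim_T1$. Comparing integrals with Riemann sums, we get for each pump
\[
\frac1{\#\Xi\,|J^+|}\sum_{\xi\in\Xi}\int_{J^+}|a_{l,\xi}(T,\omega)|^2\,d\omega=\frac1\mu\sum_{j\to l}|A_j(T)|^2+o(1)\le2+o(1),
\]
where the inequality comes from \eqref{eq:2.3}. For large $D$, the left-hand side of \eqref{eq:3.13} is therefore at most $3nM\,\#\Xi\,|J^+|$. This contradicts the choice of $T$.
\end{proof}

\section{Choice of the frequencies}
\label{sec:4}

This is the only section where the assumptions on the torus are used. We recall \cite[Theorem~2.1]{EMM}. Let $Q$ be a nondegenerate indefinite quadratic form on $\R^m$ with at least three positive eigenvalues, not proportional to a rational form. Let $\Omega=\{y:|y|<\nu(y/|y|)\}$, with $\nu$ continuous and positive. Then, for $a<b$ and $S\to\infty$, the number of integer points in $\{y\in S\Omega:a<Q(y)<b\}$ is asymptotic to the volume of this set, which is asymptotic to $C_{Q,\Omega}(b-a)S^{m-2}$.

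As in the study of pair correlations \cite{Sa}, we apply this to $|y|^2-|y'|^2$ on $\Lambda'\times\Lambda'$, where $\Lambda'$ has finite index in $\Lambda$. The signature is $(d,d)$, with $d\ge3$. Approximating continuous weights by step functions, we obtain, for $\phi\in C_c(\R^d)$ and $h\in C_c(\R)$,
\begin{equation}
\label{eq:4.1}
S^{2-2d}\sum_{y,y'\in\Lambda'}\phi\Bigl(\frac yS\Bigr)\phi\Bigl(\frac{y'}S\Bigr)h(|y|^2-|y'|^2)\longrightarrow\frac{\int h}{\covol(\Lambda')^2}\int_0^\infty\varrho(s)^2\,ds,
\end{equation}
where $\varrho(s)\,ds$ is the image of $\phi(y)\,dy$ under $y\mapsto|y|^2$. In particular, for fixed $C$,
\begin{equation}
\label{eq:4.2}
\int_\R\bigl(\#\{y\in\Lambda:|y|\le CS,\ \bigl||y|^2-E\bigr|<1\}\bigr)^2\,dE\lesssim S^{2d-2}.
\end{equation}

\begin{lemma}
\label{lem:4.1}
Let $y_0\in\R^d\setminus\{0\}$ and $\eps\in(0,1)$. There is an open interval $I\ni|y_0|^2$ with the following property. For all $E\in S^2I$ outside a set $\mathcal B_S$ of measure $o(S^2)$, every coset of $2\Lambda$ in $\Lambda$ contains a point $y$ with $|y/S-y_0|<\eps$ and $\bigl||y|^2-E\bigr|<\eps$.
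\end{lemma}

\begin{proof}
Take continuous functions $\phi,h\ge0$, supported in $\{|y-y_0|<\eps\}$ and $(-\eps,\eps)$ respectively, with $\phi(y_0)>0$ and $\int h=1$. For $\Lambda'\subset\Lambda$, set
\[
f_S(s)=S^{2-d}\sum_{y\in\Lambda'}\phi(y/S)\,h(|y|^2-S^2s).
\]
If $\Lambda'$ is a lattice of finite index, Riemann sums show that $f_S\to\varrho/\covol(\Lambda')$ in the sense of distributions. By \eqref{eq:4.1}, applied to the autocorrelation of $h$, the $L^2$ norms converge to the norm of the limit. So the convergence holds in $L^2$. A nontrivial coset $\xi+2\Lambda$ is the complement of $2\Lambda$ in the lattice $2\Lambda+\Z\xi$. Hence $f_S\to\varrho/\covol(2\Lambda)$ in $L^2$ for every coset. It remains to choose $I$ on which $\varrho$ is bounded below.
\end{proof}

Fix a configuration and an additional finite set $\mathcal S$, and let $\mathcal N=\mathcal J\sqcup\mathcal P\sqcup\mathcal R\sqcup\mathcal S$. Let $(\e_\nu)$ be the canonical basis of $\Z^{\mathcal N}$ and $\e_j'=\e_l-(p-1)\e_r-\e_j$. We call $(\m,\xi)\in\Z^{\mathcal N}\times\Lambda$ \emph{resonant} if it is of the form $(0,\xi)$, $(\e_\nu,0)$ or $(\e_j',\xi_j)$. Given frequencies $k=(k_\nu)\in\Lambda^{\mathcal N}$, we set
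\[
\m\cdot k=\sum_\nu m_\nu k_\nu,\qquad\delta(\m,\xi)=|\m\cdot k+\xi|^2-\sum_\nu m_\nu|k_\nu|^2 .
\]

\begin{lemma}
\label{lem:4.2}
There is a sequence of $k\in\Lambda^{\mathcal N}$ along which:
\begin{enumerate}
\item[(a)] $\delta(\e_j',\xi_j)\to\omega_j$ for every pair $j$;
\item[(b)] $|\m\cdot k|\to\infty$ for every $\m\ne0$;
\item[(c)] $|\delta(\m,\xi)|\to\infty$ for every nonresonant $(\m,\xi)$;
\item[(d)] $|k_\nu|\le12p\,|k_r|$ for all $\nu\in\mathcal N$ and $r\in\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose the limits $\kappa_\nu\in\R^d$ of $k_\nu/S$. Let $(\kappa_\nu)_{\nu\notin\mathcal J}$ vary in an open ball on which $10p<|\kappa_l|<11p$ for the pumps, and $1<|\kappa_\nu|<2$ for $\nu\in\mathcal R\cup\mathcal S$. Define
\[
\gamma_l=\kappa_l-(p-1)\kappa_r,\qquad\rho_l^2=2|\kappa_l|^2-2(p-1)|\kappa_r|^2-|\gamma_l|^2>0,
\]
and $\kappa_j=\frac12(\gamma_l+\rho_l\zeta_j)$, where $\zeta_j$ varies in the unit sphere of $\R^d$. The parameters form a connected analytic manifold. Consider on it the function
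\[
Q_\m=|\m\cdot\kappa|^2-\sum_\nu m_\nu|\kappa_\nu|^2 .
\]
By construction $Q_{\e_j'}=0$, that is, $|\kappa_j|^2+|\gamma_l-\kappa_j|^2=|\kappa_l|^2-(p-1)|\kappa_r|^2$. In particular $|\kappa_j|\le|\kappa_l|$.

We claim that $Q_\m\equiv0$ only if $\m$ is $0$, some $\e_\nu$ or some $\e_j'$. If $m_jm_{j'}\ne0$ for two distinct pairs, the part of $Q_\m$ which is odd in both $\zeta_j$ and $\zeta_{j'}$ is a nonzero multiple of $\zeta_j\cdot\zeta_{j'}$. If $m_j\ne0$ for exactly one pair, the part which is odd in $\zeta_j$ is
\[
m_j\rho_l\,\zeta_j\cdot\Bigl(\sum_{\nu\notin\mathcal J}m_\nu\kappa_\nu+\frac{m_j-1}2\,\gamma_l\Bigr).
\]
Its vanishing forces $\m=s\e_j+(1-s)\e_j'$ with $s=(1+m_j)/2$. Then $Q_\m=-s(1-s)\rho_l^2$, so $s\in\{0,1\}$. If all the $m_j$ vanish, $Q_\m$ is a quadratic form in free variables, and it vanishes only if $m_\nu^2=m_\nu$ and $m_\nu m_{\nu'}=0$ for $\nu\ne\nu'$. This proves the claim.

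Also, $(\m\cdot\kappa)\cdot\xi\not\equiv0$ when $\m\ne0$ and $\xi\in\Lambda\setminus\{0\}$. We fix $\kappa$ outside the zero sets of all these countably many nonzero analytic functions.

It suffices to find $k$ with $k/S\to\kappa$, as $S\to\infty$, such that (a) holds. Indeed, (b) and (d) are then clear, and $\delta(\m,\xi)=S^2(Q_\m+o(1))$. In the remaining cases of (c), $\m\ne0$ and $(\m,\xi_0)$ is resonant for some $\xi_0\ne\xi$. Then $\delta(\m,\xi_0)$ is bounded, so $\delta(\m,\xi)=2S\bigl((\m\cdot\kappa)\cdot(\xi-\xi_0)+o(1)\bigr)$.

For $\nu\in\mathcal R\cup\mathcal S$, let $k_\nu$ be a lattice point nearest to $S\kappa_\nu$. Fix a pump $l$ and $\eps\in(0,1)$. For $j\to l$, we look for $k_j$ in the form
\[
k_j=\tfrac12(k_l-z_j+y_j),\qquad z_j=(p-1)k_r-\xi_j,\qquad y_j\in k_l-z_j+2\Lambda .
\]
A computation gives $\delta(\e_j',\xi_j)-\omega_j=\frac12\bigl(|y_j|^2-E_j(k_l)\bigr)$, where
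\[
E_j(k_l)=|k_l+z_j|^2-2|z_j|^2-2(p-1)|k_r|^2+2\omega_j .
\]
Apply Lemma~\ref{lem:4.1} with $y_0=\rho_l\zeta_j$, and call $I_j$ and $\mathcal B_{S,j}$ the resulting sets. Let $k_l/S$ range over a ball around $\kappa_l$, of radius at most $\eps$, so small that the $\eps$-neighborhood of $E_j(k_l)$ lies in $S^2I_j$ for all $j\to l$ and all large $S$. There are $\gtrsim_\eps S^d$ such lattice points $k_l$. The number of those for which this neighborhood is contained in $\mathcal B_{S,j}$ is at most
\[
\frac1{2\eps}\int_{\mathcal B_{S,j}}\#\{k_l:|E_j(k_l)-E|<\eps\}\,dE\lesssim_\eps|\mathcal B_{S,j}|^{1/2}S^{d-1}=o(S^d),
\]
by the Cauchy--Schwarz inequality and \eqref{eq:4.2}. So, for large $S$, some $k_l$ avoids this for every $j\to l$. For this $k_l$ there are admissible $y_j$ with $|y_j/S-\rho_l\zeta_j|<\eps$ and $\bigl||y_j|^2-E_j(k_l)\bigr|<2\eps$. We do this for each pump, and let $\eps\to0$ slowly as $S\to\infty$.
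\end{proof}

\section{Generic solutions in $L^2$}
\label{sec:5}

Fix a configuration and a solution of \eqref{eq:2.2}. Let $\mathcal S$ have $N$ elements, attach a new angle to each of them, and set
\[
\Sigma=\frac1{\sqrt N}\sum_{\nu\in\mathcal S}e^{i\theta_\nu},\qquad U=Z+\sqrt\beta\,e^{i\vartheta(t)}\,\Sigma,
\]
where $\vartheta(t)=\int_0^t\langle\pt g_\beta(Z)\rangle$ as before. For a function $f(t,x,\theta)$ and frequencies $k$, let $f^k(t,x)$ be the result of the substitution $\theta_\nu=k_\nu\cdot x-|k_\nu|^2t$. Limits in $k$ are taken along the sequence of Lemma~\ref{lem:4.2}. For each $t$,
\begin{equation}
\label{eq:5.1}
\int_\T f^k(t,x)\,dx\to\langle f(t)\rangle\qquad\text{if }f(t)\in L^1_x(\T,C_\theta).
\end{equation}
Indeed, this holds for trigonometric polynomials by Lemma~\ref{lem:4.2}(b), and in general by density.

\begin{lemma}
\label{lem:5.1}
For every $T>0$,
\[
\lim_{N\to\infty}\ \limsup_k\ \sup_{0\le t\le T}\|\Phi_t(U^k(0))-U^k(t)\|_{L^2}=0 .
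\]
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the orthogonal projection, in $L^2_{x,\theta}$, on the span of the resonant characters $e^{i(\m\cdot\theta+\xi\cdot x)}$. Set
\[
\mathcal LU=i\pt_tU+\Delta v-\sum_j\omega_jB_je^{i\theta_j'},\qquad e_N=\mathcal LU+\mathcal Qg(U).
\]
If $|c|^2=\beta$, the central limit theorem and Gaussian integration by parts give
\[
\E\,g(z+c\Sigma)\to g_\beta(z),\qquad\E\bigl[g(z+c\Sigma)\bar\Sigma\bigr]\to c\,\pt g_\beta(z)\qquad(N\to\infty),
\]
and both sides are $O((1+|z|)\ln(2+|z|))$. By symmetry, the projection of $g(U)$ on the span of the $e^{i\theta_\nu}$, $\nu\in\mathcal S$, is $\langle g(U)\bar\Sigma\rangle\Sigma$. From \eqref{eq:2.2}, the definition of $\vartheta$ and dominated convergence, we deduce that $e_N\to0$ in $L^1((0,T),L^2_{x,\theta})$.

Let $\eps>0$, and fix $N$ so large that this norm is less than $\eps$. The function $(1-\mathcal Q)g(U)$ is within $\eps$, in the same norm, of a finite sum
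\[
V=\sum c_{\m,\xi}(t)\,e^{i(\m\cdot\theta+\xi\cdot x)}
\]
over nonresonant $(\m,\xi)$, with $C^1$ coefficients. Let $V_1$ be obtained from $V$ by dividing each coefficient by $\delta(\m,\xi)$. After the substitution, $i\pt_t+\Delta$ multiplies the character $(\m,\xi)$ by $-\delta(\m,\xi)$. So Lemma~\ref{lem:4.2}(a) and (c) give, uniformly on $[0,T]\times\T$,
\[
V_1^k=o(1),\qquad(i\pt_t+\Delta)V_1^k=-V^k+o(1),\qquad(i\pt_t+\Delta)U^k=(\mathcal LU)^k+o(1).
\]
Since $|g(z+\zeta)-g(z)|\lesssim|\zeta|^{1/2}\ln(2+|z|)$ for $|\zeta|\le1$, the function $u_{\rm app}=U^k+V_1^k$ satisfies
\[
(i\pt_t+\Delta)u_{\rm app}+g(u_{\rm app})=\bigl(e_N+(1-\mathcal Q)g(U)-V\bigr)^k+o(1)
\]
in $L^1((0,T),L^2)$. By \eqref{eq:5.1} and dominated convergence in time, the norm of the right-hand side is at most $2\eps+o(1)$. Both $u_{\rm app}$ and $u=\Phi_t(U^k(0))$ belong to $L^\infty((0,T),H^1)$, so the $L^2$ estimate based on \eqref{eq:1.2} applies to their difference. It gives $\|u(t)-u_{\rm app}(t)\|_{L^2}\le e^{2|\lambda|T}(2\eps+o(1))$ on $[0,T]$.
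\end{proof}

For $u\in L^2\setminus\{0\}$, let $u_1=u/\|u\|_{L^2}$. For $k_*\in\Lambda$, define
\[
\mathsf C_{k_*}(u)=\min_{|c|=1}\|u_1-ce^{ik_*\cdot x}\|_{L^2},\qquad
\mathsf E(u)=\|\hat u_1\|_{\ell^\infty}+d_{\rm BL}(\operatorname{law}u_1,\operatorname{law}G),
\]
where $d_{\rm BL}$ is the bounded Lipschitz distance. These functionals are bounded, continuous, and invariant under multiplication of $u$ by a nonzero complex number.

\begin{proof}[Proof of Theorem~\ref{thm:1.1}]
For an integer $K\ge1$, let $\mathcal O_K$ be the set of $\varphi\ne0$ such that
\[
\frac1T\int_0^T\mathsf C_{k_*}(\Phi_t\varphi)\,dt<\frac1K\qquad\text{for some }T\ge K\text{ and some }|k_*|\ge K .
\]
Define $\mathcal O_K'$ in the same way with $\mathsf E$ in place of $\mathsf C_{k_*}$. These sets are open by \eqref{eq:1.3}, and invariant under multiplication by nonzero constants. To prove that they are dense, it suffices to approximate a given $\varphi\in H^1\cap\mathbb S$.

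Take $p$ large and $\eta$ small. Apply Proposition~\ref{prop:3.1}, with $K$ replaced by $\max(K,\|\varphi\|_{H^1})$, and then Lemma~\ref{lem:5.1}. By Lemma~\ref{lem:4.2}(b), the plane waves which form $U^k-v$ eventually have distinct frequencies. Hence
\[
\|U^k(0)-\varphi\|_{L^2}^2=6/p,
\]
and $u(t)=\Phi_t(U^k(0))$ is as close as we wish to $U^k(t)$ on $[0,T]$.

First take $n=1$, and let $r$ be the receiver. By \eqref{eq:3.2},
\[
\|U^k(t)-R_r(t)e^{i(k_r\cdot x-|k_r|^2t)}\|_{L^2}\le\|v(t)\|_{L^2}+\sqrt{6/p}.
\]
Thus the average of $\mathsf C_{k_r}(u(t))$ over $[0,T]$ can be made $O(\eta^{1/2}+p^{-1/2})$, while $|k_r|\to\infty$. So $\mathcal O_K$ is dense.

Now take $n$ large. Since $\mu\le1/n$, \eqref{eq:3.2} shows that all the Fourier coefficients of $U^k(t)$ are $O(\|v(t)\|_{L^2}+n^{-1/2}+N^{-1/2})$. By \eqref{eq:5.1}, the law of $U^k(t)$ converges to that of $U(t)$, for each $t$. By \eqref{eq:3.3}, and the central limit theorem for $\Sigma$ and for the receivers, the distance from the law of $U-v$ to the Gaussian law of variance $1+6/p-\|v\|_{L^2}^2$ tends to zero as $n,N\to\infty$, uniformly in all the other parameters. Choosing $n$, then the configuration and $T$, then $N$ and $k$, we make the average of $\mathsf E(u(t))$ over $[0,T]$ of size $O(\eta^{1/2}+p^{-1/2})$. So $\mathcal O_K'$ is dense.

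By Baire's theorem, $\bigcap_K(\mathcal O_K\cap\mathcal O_K')$ is a dense $G_\delta$ set. For $\varphi$ in this set, let $T_K$ and $k_K$ be given by the definition of $\mathcal O_K$, and put
\[
\mathcal C=\bigcup_K\bigl\{t\in[0,T_K]:\mathsf C_{k_K}(\Phi_t\varphi)\le K^{-1/2}\bigr\}.
\]
The $K$-th set has measure at least $(1-K^{-1/2})T_K$, so $\mathcal C$ has upper density one. Each of these sets is bounded, so a large $t\in\mathcal C$ comes from a large $K$. This proves (i), and (ii) is obtained in the same way. In both cases every Fourier coefficient tends to zero, whence the weak convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1.2}]
(a) A small enough neighborhood of a compact subset of $L^2\setminus\{0\}$ contains no weakly null sequence. By Theorem~\ref{thm:1.1}, the orbits of a dense set of data leave it.

(b) We may assume that $\varphi,\psi\in H^1$. Let $\psi^*(x)=\overline{\psi(-x)}$, so that $\Phi_{-t}\psi=(\Phi_t\psi^*)^*$ and $(e^{ik\cdot x})^*=e^{ik\cdot x}$. The configuration of Proposition~\ref{prop:3.1} depends on the data only through an $H^1$ bound. We can therefore run the preceding proof with $n=1$ for $\varphi$ and $\psi^*$, with the same frequencies. After normalization, we get $\varphi',\psi'\in\mathbb S$ close to $\varphi,\psi$, and $t,t'>0$, such that $\Phi_t\varphi'$ and $\Phi_{-t'}\psi'$ are close to $ce^{ik_r\cdot x}$ and $c'e^{ik_r\cdot x}$, with $|c|=|c'|=1$. The flow maps the first of these plane waves to the second in time at most $2\pi/|k_r|^2\le1$, and we conclude by \eqref{eq:1.3}.

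(c) Take $\varphi=1$ and $n=1$ in the preceding proof, with $p$ large and $\eta$ small. By Lemma~\ref{lem:4.2}(d), $\|u(0)\|_{H^s}\lesssim1+p^{s-1/2}|k_r|^s$, whereas $\|u(t)\|_{H^s}\gtrsim|k_r|^s$ for some $t$. Let $|k_r|\to\infty$, and then $p\to\infty$.
\end{proof}

\begin{remark}[Other tori]
On a rational torus, such as $\R^d/\Z^d$, the numbers $\delta(\m,\xi)$ lie in a discrete subgroup of $\R$. The detunings then cannot fill an interval, and our argument does not apply. We do not know whether Theorem~\ref{thm:1.1} holds in this case, or in dimension $d\le2$. The proof gives no rate for the transfer, and does not decide whether a single orbit can be unbounded in $H^s$ for $0<s<1$.
\end{remark}

\appendix
\section{The localized trace formula}
\label{sec:A}

We prove Lemma~\ref{lem:3.3}. The solution of \eqref{eq:3.4} is entire in $\omega$, and
\[
\frac d{dt}(|a|^2-|b|^2)=-2(\IM\omega)|b|^2 .
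\]
For $\IM\omega\le0$ we thus have $|a|^2\ge1+|b|^2$. The function $\gamma=b/a$ is holomorphic there, with $|\gamma|\le1$, and
\[
\dot\gamma=-i\omega\gamma+iq+i\bar q\gamma^2,\qquad\ln(|a(T,\omega)|^2)=2\IM\int_0^T\bar q\,\gamma\,dt .
\]
Let $\gamma_1(t,\omega)=i\int_0^te^{-i\omega(t-s)}q(s)\,ds$. For real $\omega$, we have $2\IM\int_0^T\bar q\,\gamma_1\,dt=|\tilde q(\omega)|^2$. For $\IM\omega=-y<0$, Duhamel's formula gives first $|\gamma|\le2\eps/y$, and then $|\gamma-\gamma_1|\le4\eps^3/y^3$.

The function $2\IM\int_0^T\bar q\,(\gamma-\gamma_1)\,dt$ is bounded and harmonic in the lower half-plane, so it is the Poisson integral of its boundary values. Let $w_y$ be the convolution of $\mathbf 1_J$ with the Poisson kernel $y/(\pi(\omega^2+y^2))$. Integrating over $J-iy$, we obtain
\begin{equation}
\label{eq:A.1}
\Bigl|\int_\R w_y\,\bigl(\ln(|a(T,\omega)|^2)-|\tilde q(\omega)|^2\bigr)\,d\omega\Bigr|\le\frac{8|J|\,T\eps^4}{y^3}.
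\end{equation}
For $y=1$, this and Plancherel's theorem give $\int w_1\ln(|a|^2)\lesssim|J|\,T\eps^2$. For $y\le1$, we have $w_y\le1$ everywhere, $w_y\ge1/4$ on $J$, and $w_y\le2y\,w_1$ outside $J^+$. Since $\ln(|a|^2)\ge0$, \eqref{eq:A.1} yields
\[
\int_{J^+}\ln(|a(T,\omega)|^2)\,d\omega\ge\frac14\int_J|\tilde q|^2\,d\omega-C|J|\,T\Bigl(y\eps^2+\frac{\eps^4}{y^3}\Bigr).
\]
The choice $y=\sqrt\eps$ completes the proof.

\begin{thebibliography}{99}

\bibitem{BM} I. Bia{\l}ynicki-Birula and J. Mycielski, \emph{Nonlinear wave mechanics}, Ann. Physics \textbf{100} (1976), 62--93.

\bibitem{Bo} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000), Part I, 32--56.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{CDS} R. Carles, E. Dumas and C. Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{42} (2010), 489--518.

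\bibitem{CF} R. Carles and E. Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. \textbf{32} (2012), 2063--2077.

\bibitem{CG} R. Carles and I. Gallagher, \emph{Universal dynamics for the defocusing logarithmic Schr\"odinger equation}, Duke Math. J. \textbf{167} (2018), 1761--1801.

\bibitem{CHO} R. Carles, M. Hayashi and T. Ozawa, \emph{Low regularity solutions to the logarithmic Schr\"odinger equation}, arXiv:2311.01801.

\bibitem{Caz} T. Cazenave, \emph{Stable solutions of the logarithmic Schr\"odinger equation}, Nonlinear Anal. \textbf{7} (1983), 1127--1140.

\bibitem{CH} T. Cazenave and A. Haraux, \emph{\'Equations d'\'evolution avec non lin\'earit\'e logarithmique}, Ann. Fac. Sci. Toulouse Math. (5) \textbf{2} (1980), 21--51.

\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

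\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010), 39--113.

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. \textbf{203} (1999), 341--347.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GiG} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, Nonlinear Anal. \textbf{220} (2022), 112865.

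\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015), 71--149.

\bibitem{Ha} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014), 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi \textbf{3} (2015), e4.

\bibitem{Ki} R. Killip, \emph{Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum}, Int. Math. Res. Not. (2002), no.~38, 2029--2061.

\bibitem{Kis} S. V. Kislyakov, \emph{Interpolation of $H^p$-spaces: some recent developments}, Israel Math. Conf. Proc. \textbf{13} (1999), 102--140.

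\bibitem{Ku} S. B. Kuksin, \emph{Oscillations in space-periodic nonlinear Schr\"odinger equations}, Geom. Funct. Anal. \textbf{7} (1997), 338--363.

\bibitem{Sa} P. Sarnak, \emph{Values at integers of binary quadratic forms}, CMS Conf. Proc. \textbf{21} (1997), 181--203.

\bibitem{ZLS} V. E. Zakharov, V. S. L'vov and S. S. Starobinets, \emph{Spin-wave turbulence beyond the parametric excitation threshold}, Soviet Phys. Uspekhi \textbf{17} (1975), 896--919.

\end{thebibliography}

\end{document}
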